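# Breaking the $n^{2/3}$ barrier for Directed Steiner Forest and weighted spanners

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an $O(n^{9/14+\varepsilon})$-approximation for Directed Steiner Forest with arbitrary costs. This is the first improvement on the $O(n^{2/3+\varepsilon})$ ratio of Berman, Bhattacharyya, Makarychev, Raskhodnikova and Yaroslavtsev. The algorithm also respects distance constraints exactly, so it improves the ratio for pairwise weighted spanners from $n^{4/5+\varepsilon}$ to $n^{9/14+\varepsilon}$. For unit costs we obtain $\tilde O(\sqrt n)$ for both problems. For arbitrary costs we also give the first online algorithm with competitive ratio $n^{1-\Omega(1)}$.

## 1. Introduction

An instance of **Pairwise Weighted Spanner** [GKL] consists of:

- a simple digraph $G=(V,E)$ on $n$ vertices;
- rational costs $c_e\ge0$ and integer lengths $1\le \ell_e\le \mathrm{poly}(n)$;
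- demands $\sigma=(s,t,D)$ with $s\ne t$.

An $s$–$t$ walk is *feasible* for $\sigma$ if its length is at most $D$. An edge set *serves* $\sigma$ if it contains a feasible walk. The goal is a cheapest edge set serving all demands.

**Directed Steiner Forest** (DSF, also called Directed Steiner Network) is the case $\ell\equiv1$, $D=n$. **Distance preservers** are the case $D=\mathrm{dist}_G(s,t)$.

**Theorem 1.** For every fixed $\varepsilon>0$, Pairwise Weighted Spanner, and hence DSF, has a randomized polynomial-time $O(n^{9/14+\varepsilon})$-approximation.

**Theorem 2.** With unit costs, Pairwise Weighted Spanner has a randomized polynomial-time $\tilde O(\sqrt n)$-approximation. For unit-cost DSF and distance preservers, the same ratio is achievable online.

**Theorem 3.** For every fixed $\varepsilon>0$, online Pairwise Weighted Spanner, and hence online DSF, has a randomized polynomial-time $O(n^{2/3+\varepsilon})$-competitive algorithm.

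In the online problems the graph is known, demands arrive one at a time, and purchases are irrevocable. Competitive ratios are in expectation against an oblivious adversary. The table omits logarithmic factors.

| Problem | Best previous ratio in $n$ | Here |
|---|---|---|
| DSF | $n^{2/3+\varepsilon}$ [BBMRY] | $n^{9/14+\varepsilon}$ |
| Pairwise Weighted Spanner | $n^{4/5+\varepsilon}$ [GKL] | $n^{9/14+\varepsilon}$ |
| Unit-cost DSF | $n^{4/7+\varepsilon}$ [AB] | $n^{1/2}$ |
| Unit-cost pairwise spanners and preservers | $n^{3/5+\varepsilon}$ for unit lengths [CDKL]; otherwise $n^{4/5}$ [GLQ] | $n^{1/2}$ |
| Online unit-cost DSF | $n^{3/5+\varepsilon}$ [BL] | $n^{1/2}$ |
| Online DSF and weighted spanners | no $n^{1-\Omega(1)}$ bound | $n^{2/3+\varepsilon}$ |

Grigorescu, Kumar and Lin [GKL] asked whether weighted spanners admit an analysis like the $n^{2/3+\varepsilon}$ one for DSF. Theorem 1 goes below that ratio. The offline exponent $2/3$ and the lack of a sublinear online ratio are recorded as the current frontier in [HLMT, LMT].

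In terms of the number $k$ of demands, the best known ratio is $\tilde O(k^{1/2+\varepsilon})$ [CEGS, CEKP, GKL]. Known lower bounds include conditional $2^{\log^{1-\varepsilon}n}$ hardness [DK] and an unconditional online bound of $\exp(\Omega(\sqrt{\log n}))$ [HLMT]. We do not claim that our exponents are optimal.

### The idea of Theorem 1

Earlier algorithms combine random hubs, independent edge sampling and junction trees [FKN, BBMRY]. We extract structure from the case in which all three fail.

1. If hubs and sampling do not serve a demand, then only few tuples of vertices can occur together on the missing part of its optimal path. We compute small families containing these tuples (Section 3).
2. We buy the edges that occur in many tuples. One guessed edge of the optimum then determines a cheap set of candidate edges.
3. If junction trees also fail, these candidates include a large part of the optimum. They confine the paths of many further demands to small vertex sets, where sampling is effective (Section 4).

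The counting in step 1 is in the spirit of the container method [BMS, ST] and extends the union bound of [BBMRY]. Expanding from a guessed element of the optimum is also used in [CMV]. The sampling probabilities come from a round-or-cut procedure, as in [CFLP].

## 2. Preliminaries

We assume that $n$ is large, costs have $\mathrm{poly}(n)$ bits, and each $D$ is an integer at most $n\max_e\ell_e$. Let $\Lambda=\lceil C_0\log n\rceil$ for a large constant $C_0$. "Whp" means with failure probability $n^{-C}$, where $C$ grows with $C_0$.

Probabilities above 1 are read as 1. Offline, we redraw each random purchase until its cost is at most twice its expectation. This at most doubles failure probabilities.

The *expanded graph* has vertices $(v,i)$ for $0\le i\le n\max_e\ell_e$, and arcs $(u,i)\to(v,i+\ell_{uv})$. It has polynomial size. It lets us compute cheapest walks under a length bound and solve linear programs over flows on feasible walks.

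Given already bought edges, the *density* of an edge set is the cost of its unbought edges divided by the number of demands it newly serves. A *junction set* for a family of demands contains a feasible walk for each of them, all passing through one common vertex.

**Lemma 4** ([CDKL, Theorem 5.1], extended to costs and polynomial lengths in [GKL, Section 2.2]). Fix $\varepsilon>0$. There is a polynomial-time algorithm with the following guarantee. If some $h$ of the given demands have a junction set of cost $C$, it returns an edge set of density $O(n^\varepsilon C/h)$.

We apply Lemma 4 to the unserved demands, giving bought edges cost zero. Below, $E[W]$ and $H[W]$ denote the edges of $E$ and $H$ with both ends in $W$.

**Lemma 5.** Let $S$ be the set of bought edges and let $q\ge1$.

**(a)** Let $|W|\le q$ and $z\in\mathbb R_{\ge0}^E$. Let $R$ contain each edge independently with probability $q\Lambda z_e$. Whp, either $S\cup R$ serves $\sigma$, or we can compute $T\subseteq E[W]\setminus S$ with $z(T)<1$ that meets every feasible walk in $S\cup E[W]$.

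**(b)** Suppose we are given $\tau$ and a vertex list $W_\sigma$ for each unserved demand. Suppose there are a set $H$ of cost at most $\tau$, and $h$ unserved demands with $|W_\sigma|\le q$, each served by $S\cup H[W_\sigma]$. Then in polynomial time, whp, we find a set of density $\tilde O(q\tau/h)$.

*Proof.* (a) Put $a(v)=\min\{D+1,\mathrm{dist}_{S\cup R}(s,v)\}$ and
$$T=\{uv\in E[W]:a(u)+\ell_{uv}<a(v)\}.$$
No edge of $S\cup R$ satisfies this inequality. If $\sigma$ is unserved, then $a(t)=D+1$, so every feasible walk has an edge that does satisfy it. Hence $T$ meets every feasible walk in $S\cup E[W]$.

The set $T$ is determined by $a|_W$, so it has at most $(D+2)^q$ possible values. A fixed value with $z(T)\ge1$ is disjoint from $R$ with probability at most $e^{-q\Lambda}$. A union bound finishes the proof.

(b) Try every $q\le n$. Choose $z$ with $c\cdot z\le\tau$. For each demand with $|W_\sigma|\le q$, choose a flow of value $y_\sigma\le1$ on feasible walks in $S\cup E[W_\sigma]$ that loads each $e\notin S$ by at most $z_e$. Maximizing $\sum y_\sigma$ is a linear program of value at least $h$.

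By the harmonic-sum bound, some $y>0$ has $y\cdot|\{\sigma:y_\sigma\ge y\}|=\Omega(h/\log n)$. Apply (a) with $z/y$. The sample costs $\tilde O(q\tau/y)$. It serves every demand with $y_\sigma\ge y$, because that demand's flow rules out the set $T$. ∎

## 3. Containers for unserved paths

In Sections 3 and 4, $H$ is an optimal solution and $c(H)\le\tau\le2c(H)$. We find $\tau$ by trying geometrically spaced values; the case $c(H)=0$ is trivial. For an integer $1\le d\le n^{1/14}$, put
$$\alpha=n^{9/14},\qquad N=\alpha d,\qquad L=d\tau/n^{5/7}.$$
Then $n^2L/N=\alpha\tau$.

**Lemma 6.** Let $S$ be the set of bought edges, and let $x\in[0,1]^E$ satisfy $c\cdot x\le\tau$. In polynomial time we can extend $S$ to a set $S'$, at cost $\tilde O(\alpha\tau)$, so that the following holds whp. For every demand $\sigma$ not served by $S'$ we obtain:

- a set $T_\sigma\subseteq E\setminus S$ with $x(T_\sigma)\le1/\Lambda$;
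- families $Q_j(\sigma)\subseteq V^j$ for $j=3,4$, of size at most $N_j=\tilde O(\alpha d^{j+1})$.

Call a feasible path $P$ *eligible* if $c(P\setminus S)\le L$ and $P\cap T_\sigma=\emptyset$. Every eligible path has a subpath $K$, its *core*, such that:

1. $K$ extends to a feasible walk using edges of $S'$;
2. $V(K)^j\subseteq Q_j(\sigma)$ for $j=3,4$.

The rest of this section proves the lemma.

### 3.1 Purchases

Let $\delta_i(u,v)$ be the minimum length of a $u$–$v$ path whose edges outside $S$ cost at most $iL$, or $\infty$ if there is none. Then
$$\delta_{i+1}(u,w)\le\delta_i(u,v)+\delta_1(v,w).$$
Make the following independent purchases, ignoring paths that do not exist.

- **Edges.** Buy a set $R$ containing each edge with probability $\alpha\Lambda^7x_e$.
- **Pairs.** For each $(u,v)$, with probability $\Lambda/N$ buy a path attaining $\delta_3(u,v)$.
- **Hubs.** For each power of two $r\le n$, make each vertex an $r$-hub with probability $\Lambda r/N$. For each $r$-hub $w$ and each vertex $u$, with probability $\Lambda/r$ buy paths attaining $\delta_2(u,w)$ and $\delta_2(w,u)$.

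The cost is $\tilde O(\alpha\tau+n^2L/N)=\tilde O(\alpha\tau)$.

### 3.2 Exploration

Fix $\sigma=(s,t,D)$. We explore $S\cup R$ from both terminals, without looking at the pair and hub purchases.

The *state* consists of sets $A\ni s$ and $B\ni t$, with labels $a$ and $b$ in $\{0,\dots,D\}$. Each $a(u)$ is the length of an $s$–$u$ walk in $S\cup R$. Each $b(v)$ is the length of a $v$–$t$ walk there. Initially $A=\{s\}$, $B=\{t\}$, and both labels are zero. Sets only grow and labels only decrease. Define
$$\Pi=\{(u,v)\in A\times B:a(u)+\delta_3(u,v)+b(v)\le D\}.$$

Either of the following conditions implies that $S'$ serves $\sigma$ whp.

**(C1)** $|\Pi|>N$.

**(C2)** For some power of two $r$, more than $N/r$ vertices $w$ have $r$-element sets $A_w\subseteq A$ and $B_w\subseteq B$ with
$$a(u)+\delta_2(u,w)+\delta_2(w,v)+b(v)\le D\quad\text{for all }u\in A_w,\ v\in B_w.$$

Under (C1), whp we buy the path of some pair in $\Pi$. Under (C2), whp one such $w$ is an $r$-hub, and we buy a path to it from $A_w$ and a path from it to $B_w$.

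The exploration proceeds in *rounds*. Each round has a rule that, given the current state, declares some pairs $(u,h)$ with $u\notin A$ *useful*. In all our rules, usefulness implies $h\le D$ and is preserved when $h$ decreases.

For an edge $u^-u$ with $u^-\in A$, put $h=a(u^-)+\ell_{u^-u}$. The edge is *active* if either

- $u\in A$ and $h<a(u)$, or
- $u\notin A$ and $(u,h)$ is useful.

While $S\cup R$ has an active edge, put $u$ in $A$ and set $a(u)=h$. The set $B$ is treated symmetrically, with edges reversed. When $S\cup R$ has no active edge, add all active edges of $G$ to $T_\sigma$ and end the round. A round takes polynomial time, and $T_\sigma$ is disjoint from $S\cup R$.

For an eligible path $P$, let $\preceq$ be its vertex order. Let $\mathrm{pre}(y)$ and $\mathrm{suf}(y)$ be the lengths of $P[s,y]$ and $P[y,t]$. Since $P$ avoids $T_\sigma$, induction along $P$ gives the following at the end of every round.

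> **(∗)** If all vertices of $P[s,y]$ lie in $A$, then $a(y)\le\mathrm{pre}(y)$. If $u$ is the first vertex of $P$ outside $A$, then $(u,\mathrm{pre}(u))$ is not useful.

The symmetric statements hold for $B$.

### 3.3 A simultaneous binary search

**Claim 7.** Let $X\subseteq V$, and let $r,g\ge1$ be integers with $r|X|\le2\alpha g$. Using $O(\log n)$ rounds, each adding at most $2\alpha$ vertices, we can compute thresholds $p:X\to\{0,\dots,D+1\}$ and lists $F(y)$, $y\in V$, of size $O(g\log n)$, such that:

1. If $p(w)\le D$, then at least $r$ vertices $u\in A$ have $a(u)+\delta_2(u,w)\le p(w)$.
2. Suppose $y\preceq w$ on an eligible path $P$, and $P[s,y]$ has a vertex outside $A$. If $w\in X$ and $\mathrm{pre}(w)<p(w)$, then $w\in F(y)$.

Both properties persist through later rounds.

*Proof.* Each $w\in X$ holds an integer interval $[\mathrm{lo}(w),\mathrm{hi}(w)]$, initially $[0,D+1]$. At the start of a round, set $\theta(w)=\lfloor(\mathrm{lo}(w)+\mathrm{hi}(w))/2\rfloor$.

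Call $w$ *open* if $\mathrm{lo}(w)<\mathrm{hi}(w)$ and fewer than $r$ vertices $u\in A$ currently satisfy $a(u)+\delta_2(u,w)\le\theta(w)$. Put
$$\Gamma_i(y,h)=\{w\text{ open}:h+\delta_i(y,w)\le\theta(w)\}.$$
Declare $(u,h)$ useful if $|\Gamma_2(u,h)|>g$. Nothing is useful on the sink side.

Each addition to $A$ raises the count of more than $g$ open vertices. A vertex closes when its count reaches $r$. So the round makes at most $r|X|/g\le2\alpha$ additions.

At the end of the round, add to each $F(y)$ the largest of the nested sets $\Gamma_1(y,h)$, $h\ge0$, that has size at most $g$. Then set $\mathrm{lo}(w)=\theta(w)+1$ for open $w$, and $\mathrm{hi}(w)=\theta(w)$ for the others. After $O(\log n)$ rounds each interval is a single point $p(w)$. The rule for lowering $\mathrm{hi}$ gives property 1.

For property 2, we have $p(w)>0$. So $p(w)=\theta(w)+1$ for some round in which $w$ ended open. At the end of that round, let $u\preceq y$ be the first vertex of $P$ outside $A$. Then
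$$w\in\Gamma_1(y,\mathrm{pre}(y))\subseteq\Gamma_2(u,\mathrm{pre}(u)).$$
The last set has size at most $g$ by (∗). Hence $w$ was added to $F(y)$. ∎

### 3.4 The schedule

1. Let $X_1=\{w:\delta_1(s,w)+\delta_1(w,t)\le D\}$. This set contains every vertex of every eligible path. If $|X_1|>N$, stop: (C2) holds with $r=1$.

2. For $r=2,4,\dots$, up to the first power of two above $n$, apply Claim 7 to $(X_{r/2},r,d)$ from both sides. This gives $p_r,F_r$ on the source side and $p'_r,F'_r$ on the sink side. Put
$$X_r=\{w\in X_{r/2}:p_r(w)+p'_r(w)\le D\}.$$
If $|X_r|>N/r$, stop: (C2) holds. Otherwise the size hypothesis of Claim 7 holds for the next $r$. The last $X_r$ is empty by property 1.

3. Apply Claim 7 to $(X_1,d+1,d^2)$ on the source side, obtaining $p^*,F^*$. This is allowed because $(d+1)N\le2\alpha d^2$.

4. Run one last round. Here $(u,h)$ is useful if more than $d$ vertices $v\in B$ satisfy $h+\delta_3(u,v)+b(v)\le D$. Use the symmetric rule on the sink side. Stop if (C1) ever holds. Each addition enlarges $\Pi$ by more than $d$, so there are at most $\alpha+1$ additions.

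If the exploration stops early, $\sigma$ is served whp. Assume that it runs to completion, so $|\Pi|\le N$.

**The weight of $T_\sigma$.** There are $O(\log^2n)$ rounds, and $|A|+|B|=O(\alpha\log^2n)$. The sequence of end-of-round states therefore has a description of $O(\alpha\log^5n)$ bits. It determines $T_\sigma$ without further reference to $R$.

A fixed set of $x$-weight above $1/\Lambda$ is disjoint from $R$ with probability at most $e^{-\alpha\Lambda^6}$. By a union bound, $x(T_\sigma)\le1/\Lambda$ whp.

### 3.5 Cores and their tuples

Suppose $\sigma$ is unserved and $P$ is eligible. Then $t\notin A$ and $s\notin B$. Let $u$ be the first vertex of $P$ outside $A$, with predecessor $u^-$. Let $v$ be the last vertex outside $B$, with successor $v^+$.

If $v^+\preceq u^-$, then (∗) gives $a(u^-)+b(u^-)\le D$, a contradiction. So we may define $K=P[u^-,v^+]$. By (∗), $K$ extends to a feasible walk using $S\cup R$, and $(u^-,v^+)\in\Pi$.

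Let $y\preceq z$ be internal vertices of $K$, so $u\preceq y\preceq z\preceq v$. We prove three facts.

**(i) Every vertex $w$ of $P[y,z]$ lies in $\bigcup_r(F_r(y)\cup F'_r(z))$.**

Choose $r$ with $w\in X_{r/2}\setminus X_r$. Then
$$\mathrm{pre}(w)+\mathrm{suf}(w)\le D<p_r(w)+p'_r(w).$$
So property 2 of Claim 7 applies on at least one side.

**(ii) The vertex $u^-$ is among the $d$ vertices of $A$ with smallest $a(\cdot)+\delta_2(\cdot,z)$. Symmetrically, $v^+$ is among the $d$ vertices of $B$ with smallest $\delta_2(y,\cdot)+b(\cdot)$.**

The set $U=\{u'\in A:a(u')+\delta_2(u',z)\le\mathrm{pre}(z)\}$ contains $u^-$. Every $u'\in U$ satisfies $a(u')+\delta_3(u',v)+\mathrm{suf}(v)\le D$. By (∗), the pair $(v,\mathrm{suf}(v))$ is not useful after the last round. Hence $|U|\le d$.

**(iii) $z\in F^*(y)$.**

If $p^*(z)\le\mathrm{pre}(z)$, property 1 would give $|U|\ge d+1$. So $\mathrm{pre}(z)<p^*(z)$, and property 2 applies.

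Let $W(y,z)$ be the union of the lists in (i) and (ii). It has size $\tilde O(d)$ and does not depend on $P$. Define $Q_j(\sigma)$ to consist of the $j$-tuples of the following types.

| Type of tuple | Number |
|---|---|
| All entries come from one pair in $\Pi$ | $O(N)$ |
| Some entry is $y\in X_1$, and the others lie in $W(y,y)$ | $\tilde O(Nd^{j-1})$ |
| Two entries are $y\in X_1$ and $z\in F^*(y)$, and the others lie in $W(y,z)$ | $\tilde O(N\cdot d^2\cdot d^{j-2})$ |

A tuple from $V(K)$ with no internal vertex has the first type. For any other tuple, let $y$ and $z$ be its first and last internal vertices along $P$. By (i)–(iii), it has the second type if $y=z$ and the third type otherwise. The total is $\tilde O(Nd^j)=\tilde O(\alpha d^{j+1})$. This proves Lemma 6. ∎

## 4. Proof of Theorem 1

Suppose there are $k$ demands, and put $\rho=\alpha\tau/k$. We show how to serve $k/4$ of them at cost $O(n^\varepsilon\alpha\tau)$. Repeating this $O(\log n)$ times and rescaling $\varepsilon$ proves the theorem.

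Call an edge set *good* if its density is at most $C_\varepsilon n^\varepsilon\rho$, for a sufficiently large constant $C_\varepsilon$. We regard edges as ordered pairs, so $(e,w)$ is a triple of vertices and $(e,e')$ is a 4-tuple.

### 4.1 One attempt

An attempt takes a vector $x\in[0,1]^E$ with $c\cdot x\le\tau$. It first buys good sets returned by Lemma 4, as long as there are any.

Let $d_0$ be the largest power of two at most $n^{1/14}$. The attempt then runs a *phase* for each $d=d_0,d_0/2,\dots,1$.

**Step A.** Apply Lemma 6. For served demands, take $T_\sigma$ and $Q_j(\sigma)$ to be empty.

**Step B.** Let $\deg_j(e)$ count the tuples beginning with $e$, summed over all families $Q_j(\sigma)$. Buy every edge with $c_e\le\rho\deg_j(e)/N_j$ for $j=3$ or $j=4$. Since $\sum_e\deg_j(e)\le kN_j$, this costs at most $2\alpha\tau$. Every unbought edge now satisfies
$$\deg_j(e)<N_jc_e/\rho\qquad(j=3,4).\tag{1}$$

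**Step C.** Let $m(e_0,e)$ be the number of demands with $(e_0,e)\in Q_4(\sigma)$. For each edge $e_0$ and each $\lambda\in\{1,\dots,k\}$, define
$$E'=\{e\text{ unbought}:c_e\le2\tau\, m(e_0,e)/\lambda\},\qquad W_\sigma=\{w:(e,w)\in Q_3(\sigma)\text{ for some }e\in E'\}.\tag{2}$$
Run Lemma 5(b) on each of these systems of lists. Run it also on the system in which $W_\sigma$ consists of all vertices occurring in $Q_3(\sigma)$. Run Lemma 4 as well. If any call returns a good set, buy one such set and repeat Step C. Otherwise the phase ends.

Good sets cost $O(n^\varepsilon\rho k)$ in total. So an attempt costs $O(n^\varepsilon\alpha\tau)$ and takes polynomial time.

### 4.2 Each phase makes progress

Call $\sigma$ *safe* if $H$ avoids its sets $T_\sigma$ from all phases. For an edge set $S$, put
$$\mathrm{res}_S(\sigma)=\min\{c(P\setminus S):P\subseteq H\cup S\text{ is a feasible path}\}.$$

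Consider a phase that starts with bought set $S$ and ends with $S^+$. Call $\sigma$ *stuck* if all of the following hold:

- it is safe and not served by $S^+$;
- $\mathrm{res}_S(\sigma)\le L$;
- either $d=1$ or $\mathrm{res}_{S^+}(\sigma)>L/2$.

**Lemma 8.** Whp, fewer than $k/\Lambda$ demands are stuck in each phase.

*Proof.* Suppose otherwise. Each stuck demand has an eligible path in $H\cup S$; let $K_\sigma$ be its core.

If $d=1$, the lists of all vertices in $Q_3(\sigma)$ have size $\tilde O(\alpha)$ and contain the cores. Lemma 5(b) then finds a set of density $\tilde O(\rho)$, so Step C could not have ended.

Now let $d>1$, and put $J_\sigma=K_\sigma\setminus S^+\subseteq H$. Since $S^+\cup J_\sigma$ serves $\sigma$,
$$L/2<c(J_\sigma)\le L.$$
Put $\eta=\alpha L/\tau=d/n^{1/14}\le1$.

*Pruning.* Suppose a subset $Y$ of the union of the remaining $J_\sigma$ meets fewer than $kc(Y)/(2\Lambda\tau)$ of them. Discard the demands it meets, and repeat. The sets $Y$ used are disjoint subsets of $H$, so at most $k/(2\Lambda)$ demands are discarded. At least $k/(2\Lambda)$ remain, and among them
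$$\text{every }Y\subseteq\textstyle\bigcup J_\sigma\text{ meets at least }kc(Y)/(2\Lambda\tau)\text{ of the sets }J_\sigma.\tag{3}$$

*Choosing an edge.* The remaining sets $J_\sigma$ have total cost at least $kL/(4\Lambda)$, and $c(H)\le\tau$. So some edge $e_0$ lies in $\lambda$ of them, where
$$\lambda\ge kL/(4\Lambda\tau).$$
Consider $E'$ and the lists in (2) for this $e_0$ and $\lambda$. The edge $e_0$ is unbought and $c_{e_0}\le L$. By (1),
$$c(E')\le\frac{2\tau}{\lambda}\deg_4(e_0)\le\frac{2\tau N_4L}{\lambda\rho}\le\frac{8\Lambda\tau N_4}{\alpha}.$$
Using (1) again,
$$\sum_\sigma|W_\sigma|\le\sum_{e\in E'}\deg_3(e)\le\frac{N_3\,c(E')}{\rho}\le\frac{8\Lambda kN_3N_4}{\alpha^2}=\tilde O(kd^9).\tag{4}$$

*The set $E'$ contains an expensive part of $H$.* Let $\lambda_e$ count the remaining $J_\sigma$ that contain both $e_0$ and $e$. Lemma 6 gives $\lambda_e\le m(e_0,e)$. So every $e\notin E'$ with $\lambda_e>0$ has $\lambda_e<\lambda c_e/(2\tau)$. These edges lie in $H$, so their values $\lambda_e$ sum to at most $\lambda/2$.

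Therefore at least $\lambda/2$ of the sets $J_\sigma$ through $e_0$ lie entirely in $E'$. Let $Y$ be their union. Then $Y\cup S^+$ is a junction set for these demands, through the tail of $e_0$. Lemma 4 found no good set, so
$$c(Y)\ge\rho\lambda/2\ge\eta\tau/(8\Lambda).$$

*Many demands have short, correct lists.* By (3), $Y$ meets $J_\sigma$ for $h\ge\eta k/(16\Lambda^2)$ demands. For each of them, $K_\sigma$ contains an edge of $E'$. By Lemma 6, $W_\sigma$ then contains every vertex of $K_\sigma$. Thus $S^+\cup H[W_\sigma]$ serves $\sigma$.

By (4), at least half of these demands have $|W_\sigma|=\tilde O(kd^9/h)$. Lemma 5(b) therefore finds a set of density
$$\tilde O\!\left(\frac{kd^9\tau}{h^2}\right)=\tilde O\!\left(\frac{d^9\tau}{\eta^2k}\right)=\tilde O(\eta^7\rho),$$
where we used $d^9=\eta^9\alpha$. This set is good, contradicting the end of Step C. ∎

Let $L_0\ge\tau/(2\alpha)$ be the value of $L$ in the first phase. When that phase begins, fewer than $k/8$ demands have $\mathrm{res}_S(\sigma)>L_0$. Otherwise some edge of $H$ would lie on the paths of at least $kL_0/(8\tau)\ge k/(16\alpha)$ of them. Then $H\cup S$ would be a junction set of density at most $16\rho$, and Lemma 4 would have returned a good set.

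The value of $L$ halves from phase to phase. Hence a safe demand that starts with $\mathrm{res}_S(\sigma)\le L_0$ and is never served is stuck in some phase. There are at most $\Lambda/8$ phases, so Lemma 8 bounds the number of such demands by $k/8$. We conclude that, whp,

> an attempt leaves at most $k/4$ safe demands unserved.

### 4.3 Finding $x$

Let $\mathcal X=\{x\in[0,1]^E:c\cdot x\le\tau\}$. This convex set contains the indicator vector $\mathbf 1_H$. Start with $x=0$ and run an attempt. If it serves at least $k/4$ demands, we are done.

Otherwise discard its purchases. More than $k/2$ demands were unsafe. Let $g_e$ be the fraction of demands for which $e$ belongs to some $T_\sigma$. Then
$$g\cdot x\le1/8,\qquad g\cdot\mathbf 1_H>1/2,\qquad\|g\|_2^2\le|E|.$$

Replace $x$ by the Euclidean projection of $x+g/(4|E|)$ onto $\mathcal X$. Projection does not increase the distance to $\mathbf 1_H$. So $\|x-\mathbf 1_H\|_2^2$ decreases by at least
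$$\frac{2}{4|E|}\cdot\frac38-\frac1{16|E|}=\frac1{8|E|}.$$
It is initially at most $|E|$. Hence, whp, one of the first $8|E|^2+1$ attempts succeeds. We impose this limit for every guess of $\tau$ and return the cheapest complete solution found. This proves Theorem 1. ∎

## 5. Unit costs: proof of Theorem 2

Solve the standard relaxation: minimize $\sum_ex_e$, subject to each demand having a distribution on feasible paths that uses each edge $e$ with probability at most $x_e$. Its value is at most $\mathrm{OPT}$.

We will sample edges and then add hubs. The point is that a demand whose walks still need $j$ new edges has $j\sqrt n$ usable hubs. To prove this, we first replace the path distribution by a memoryless walk.

An acyclic unit flow $\varphi$ defines a random walk from its source, in which each outgoing arc is chosen in proportion to its flow. This walk uses every arc $a$ with probability $\varphi(a)$.

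**Lemma 9.** There is $\Gamma=O(\Lambda^2)$ such that, for every demand, there is an acyclic unit flow $\varphi$ with these properties:

- Its network has $O(1)$ copies of each vertex, and its arcs are copies of edges of $G$ or auxiliary arcs.
- Its source–sink paths project to $s$–$t$ walks in $G$.
- The total flow on copies of $e$ is at most $\Gamma x_e$.
- Its random walk is feasible with probability at least $1/\Gamma$.

The lemma is used only in the analysis. For DSF and distance preservers it follows by cancelling cycles in the LP flow.

*Proof.* Add a copy $t'$ of $t$, with auxiliary edges $t\to t'$ of lengths $0,\dots,D$. Extend each path in the distribution to have length exactly $D$.

For a potential $\pi$ with $\pi(s)=0$ and $\pi(t')=D$, put $\ell_\pi(uv)=\ell_{uv}+\pi(u)-\pi(v)$. By integrality, an $s$–$t'$ walk of total $\ell_\pi$-length below 1 is feasible. For a measure $\nu$ on paths, put
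$$\|P\|_\pi=\sum_{e\in P}|\ell_\pi(e)|,\qquad M(\nu)=\min_\pi\sum_P\nu(P)\|P\|_\pi.$$

Start with the given distribution, for which $M(\nu)\le2D$. Let $M=M(\nu)$, with minimizer $\pi$. If $M\le1/4$, stop. Otherwise obtain $\nu'$ by deleting the paths with $\|P\|_\pi>\Lambda M$. If $M(\nu')\le M/2$, repeat with $\nu'$; if not, stop. Each deletion loses mass at most $1/\Lambda$, and there are $O(\log D)$ deletions. So mass at least $1/2$ remains.

If $M\le1/4$, normalize the flow of $\nu$ and cancel its cycles. Its random walk has $\mathbb E\|P\|_\pi\le1/2$, so it is feasible with probability at least $1/2$.

Otherwise let $f$ be the flow of $\nu'$. We have
$$\sum_ef_e\ell_\pi(e)=0,\qquad\sum_ef_e|\ell_\pi(e)|\le M,\qquad M(\nu')>M/2.$$
By LP duality, $M(\nu')$ is the maximum of $\sum_ey_e\ell_\pi(e)$ over vectors with $|y_e|\le f_e$ that are conserved at all vertices except $s,t'$. For a maximizer $y$, the flow $g=f-y$ satisfies
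$$0\le g\le2f,\qquad\sum_eg_e\ell_\pi(e)<-M/2.$$
Cycles have positive length, so we may cancel them in $g$.

Put $\kappa_e=|\ell_\pi(e)|/(16\Lambda M)$, which is at most 1 on the support of $f$. Build a flow on three copies of the graph as follows.

- Copy 2 carries $g$, except that a $\kappa_e$ fraction of the flow on each edge $e$ is redirected to the head of $e$ in copy 3.
- For each path $P$ of $\nu'$ and each $e\in P$ with head $v$, send $\nu'(P)\kappa_eg_e/f_e$ units along $P[s,v]$ in copy 1, and then by an auxiliary arc to $v$ in copy 2. Send the same amount along $P[v,t']$ in copy 3.

The second rule restores flow conservation. Since $\sum_{e\in P}\kappa_eg_e/f_e\le1/8$, copies 1 and 3 together carry at most $f/8$. Cancel their cycles, and attach a common source and sink. The result is an acyclic flow of some value $\omega\le3$, with at most $3x_e$ on the copies of $e$. Divide it by $\omega$ to obtain $\varphi$.

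For the random walk of $\varphi$, let $Y$ be the sum of $|\ell_\pi|$ over steps starting in copy 2. Let $Z$ be the sum of $\ell_\pi$ over those steps, plus the sum of $|\ell_\pi|$ over all other steps. Then $Z\ge-Y$, the walk is feasible when $Z<0$, and
$$\omega\,\mathbb EZ\le-M/2+M/8=-3M/8.$$

A step along $e$ stays in copy 2 with probability $1-\kappa_e\le e^{-\kappa_e}$. Hence $\Pr[Y>16\Lambda M(z+1)]\le e^{-z}$ for $z\ge0$, and $\mathbb EY^2=O(\Lambda^2M^2)$. By Cauchy–Schwarz,
$$\frac{3M}{8\omega}\le\mathbb E[Y\mathbf 1_{Z<0}]\le O(\Lambda M)\sqrt{\Pr[Z<0]}.$$
Thus $\omega=\Omega(1/\Lambda)$ and $\Pr[Z<0]=\Omega(1/\Lambda^2)$, as required. ∎

Put $m=\lceil\sqrt n\,\Gamma\Lambda^3\rceil$ and $\beta=m\Gamma\Lambda^2=\tilde O(\sqrt n)$. Let $R$ contain each edge independently with probability $1-e^{-\beta x_e}$.

**Lemma 10.** Whp, every demand is either served by $R$ or has the following property. For some power of two $j=O(n)$, at least $j\sqrt n$ vertices lie on feasible walks with at most $j$ edges outside $R$.

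*Proof.* Give each arc $a$ of the flow $\varphi$ an independent Poisson number of tokens, with mean $m\Lambda^2\varphi(a)$. The copies of $e$ have total mean at most $\beta x_e$. So we can couple the tokens with $R$ so that every edge with a token belongs to $R$.

Let $\varphi(z)$ be the flow through a node $z$. In random order, the tokens leaving $z$ are a Poisson number, with mean $m\Lambda^2\varphi(z)$, of independent samples of the walk's next step. Extend them to an infinite sequence of independent samples. Run $m$ walks, each taking the next unused sample at every node. These walks are independent copies of the walk of $\varphi$.

Call $z$ *light* if $\varphi(z)<1/m$. Since the network is acyclic, Chernoff bounds give the following whp:

- every node $z$ is visited at most $\Lambda\max\{1,m\varphi(z)\}$ times;
- every step from a node that is not light uses a token;
- at least $m/(2\Gamma)$ walks are feasible.

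If a feasible walk visits no light node, it lies in $R$. Otherwise, for some power of two $j$, there are $\Omega(m/(\Gamma\log n))$ feasible walks that each visit between $j/2$ and $j$ light nodes. Each has at most $j$ edges outside $R$. Every light node is visited at most $\Lambda$ times, so these walks cover $\Omega(mj/(\Gamma\Lambda\log n))\ge j\sqrt n$ vertices of $G$. ∎

**Offline algorithm.** Buy $R$. For each power of two $j=O(n)$, make each vertex a $j$-hub with probability $\Lambda/(j\sqrt n)$. Between each terminal and each $j$-hub, in both directions, buy a shortest path among those with at most $j$ edges outside $R$, if one exists.

By Lemma 10, whp all demands are served. Every terminal touches an edge of the optimum, so there are at most $2\,\mathrm{OPT}$ terminals. For each $j$, the expected number of new edges is at most
$$2\,\mathrm{OPT}\cdot\frac{n\Lambda}{j\sqrt n}\cdot2j=\tilde O(\sqrt n)\,\mathrm{OPT}.$$
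Also $\mathbb E|R|\le\beta\,\mathrm{OPT}$. This proves the offline statement.

**Online algorithm.** We use the following standard result.

**Fact A** [AAABN, BN]. Given $p$ variables with nonnegative costs, and subsets $C$ of them arriving online, a deterministic algorithm maintains a nondecreasing vector $x\in[0,1]^p$ with $x(C)\ge1$ for all subsets so far. Its cost is $O(\log p)$ times the optimum.

We only submit subsets of current weight below $1/2$, so there are at most $2p$ submissions.

For DSF, submit minimum $s$–$t$ cuts until their weight is at least $1/2$. For preservers, do this in the subgraph of shortest $s$–$t$ paths. Then $2x$ is feasible for the relaxation.

Maintain $R$ for the vector $2x$ using fixed random thresholds, and choose the hubs in advance. For an unserved demand, find a $j$-hub on a feasible walk with at most $j$ edges outside $R$. Buy each half of the walk, unless a half with the same terminal, hub, $j$ and direction was bought earlier. The earlier half suffices: any path will do for DSF, and all halves are shortest paths for preservers. The offline cost bound therefore applies.

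If a low-probability failure leaves a demand unserved, buy its cheapest feasible path. This has a negligible effect on the expected cost, and we do the same in the next section. ∎

## 6. Online with arbitrary costs: proof of Theorem 3

We put junction trees, treated as in [CEKP, GLQ], and the cuts of Lemma 5(a) into a single covering problem. We need two more standard results.

**Fact B** (height reduction [HRZ, CEGS]). Fix $\varepsilon>0$. From a rooted digraph on $p$ vertices, one can build in polynomial time a rooted tree whose nodes are labelled by vertices. Its root is labelled by the given root. Each tree edge represents a path between its labels and has that path's cost. For every rooted out-arborescence of cost $C$, some rooted subtree of cost $O(p^\varepsilon C)$ includes all the arborescence's vertices among its labels.

**Fact C** (online tree rounding [AAABN]). Given a polynomial-size rooted tree with capacities that increase over time, one can maintain a growing random rooted subtree. Its expected cost is $\tilde O(1)$ times the fractional cost. At any fixed time, whp it reaches any fixed node set to which the root can send a unit of flow.

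Assume for now that $\mathrm{OPT}\le\tau$. Put $\alpha=n^{2/3}$ and $L=\tau/\alpha$. Define $\delta_1$ as in Section 3 with $S=\emptyset$, and let
$$W_\sigma=\{w:\delta_1(s,w)+\delta_1(w,t)\le D\}.$$

**Large lists.** At the start, make each vertex a hub with probability $\Lambda/\alpha$. Buy the $\delta_1$-paths in both directions between each hub and every vertex. The expected cost is $\tilde O(n^2L/\alpha)=\tilde O(\alpha\tau)$. Whp this serves all demands with $|W_\sigma|>\alpha$.

**The covering problem.** For every vertex $r$, apply Fact B to the expanded graph rooted at $(r,0)$, obtaining a tree $\mathcal T_r^+$. Obtain $\mathcal T_r^-$ in the same way from the reverse of $G$. Run Fact A with one variable for each edge of $G$ and one for each tree edge.

Consider a demand with $|W_\sigma|\le\alpha$. Let $\phi_r^-(i)$ be the maximum flow in $\mathcal T_r^-$, under capacities $x$, from the root to nodes labelled $(s,i')$ with $i'\le i$. Define $\phi_r^+(i)$ likewise for $t$. Put
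$$\phi_r=\max_{0\le i\le D}\min\{\phi_r^-(i),\phi_r^+(D-i)\}.$$

Take the largest $i\in\{-1,\dots,D\}$ with $\phi_r^-(i)\le\phi_r$. Then also $\phi_r^+(D-i-1)\le\phi_r$. Let $C_r$ be the union of the two corresponding minimum cuts. It has weight at most $2\phi_r$. It meets every pair of rooted subtrees reaching labels $(s,i_1)$ and $(t,i_2)$ with $i_1+i_2\le D$.

When the demand arrives, repeat the following steps.

1. If $\sum_r\phi_r\ge1/8$, stop.
2. Draw $\Lambda$ fresh test samples as in Lemma 5(a), with $S=\emptyset$, $W=W_\sigma$, $q=\alpha$ and $z=4x$. Do not buy them. If all of them serve $\sigma$, stop.
3. Otherwise, whp we obtain a set $T$ with $x(T)<1/4$. Submit $T\cup\bigcup_rC_r$, whose weight is below $1/2$.

The submitted constraints have a solution of cost $\tilde O(n^\varepsilon\alpha\tau)$. To see this, fix a feasible path in the optimum $H$ for each demand.

A path of cost at most $L$ lies in $E[W_\sigma]$, so $H$ meets its sets $T$. All costlier paths can be hit by $O(\alpha\log n)$ vertices: sample edges of $H$ in proportion to cost and take their tails. At each such vertex $r$, the shortest-path in- and out-arborescences of $H$ cost at most $\tau$ each. They lift to the expanded graphs. Fact B gives subtrees of cost $O(n^\varepsilon\tau)$ that meet $C_r$ for every demand routed through $r$.

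Thus Fact A keeps the fractional cost at $\tilde O(n^\varepsilon\alpha\tau)$.

**Rounding.** All rounding choices are independent of the test samples, and hence of $x$.

Maintain and buy $\Lambda$ independent edge samples, each distributed as a test sample, using fixed random thresholds. Their cost is $\tilde O(\alpha)$ times the fractional cost *on $E$*. To account for this factor, give each variable $e\in E$ cost $\alpha c_e$ in Fact A. The comparison solution above still costs $\tilde O(n^\varepsilon\alpha\tau)$, since its part in $E$ is $H$. The samples now cost $\tilde O(1)$ times the covering objective.

If the loop stops in step 2, then whp a single sample serves $\sigma$ with probability at least $1/2$. So the bought samples serve it whp.

For each $r$ and each power of two $j\le32n$, select $(r,j)$ in advance with probability $\Lambda/j$. For each selected pair, run Fact C on both trees of $r$ with capacities $jx$, and buy the represented paths. The expected cost is again $\tilde O(1)$ times the covering objective.

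If the loop stops in step 1, the roots with $\phi_r\ge1/(16n)$ have $\sum_r\phi_r\ge1/16$. For each such root, take the least power of two $j\ge1$ with $j\phi_r\ge1$. The pair $(r,j)$ is selected with probability at least $\min\{1,\Lambda\phi_r/2\}$. Whp one of these pairs is selected, and its two subtrees give a feasible walk through $r$.

**Unknown optimum.** Serve demands with zero-cost edges while this is possible. Then start with $\tau$ equal to the least positive cost. Whenever the covering objective would exceed the bound above, double $\tau$ and restart from the current demand. This happens only when $\tau<\mathrm{OPT}$. The costs form a geometric series with total $\tilde O(n^{2/3+\varepsilon})\,\mathrm{OPT}$. Rescaling $\varepsilon$ proves Theorem 3. ∎

## References

- **[AAABN]** N. Alon, B. Awerbuch, Y. Azar, N. Buchbinder, J. Naor. A general approach to online network optimization problems. *ACM Trans. Algorithms*, 2006.
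- **[AB]** A. Abboud, G. Bodwin. Reachability preservers: new extremal bounds and approximation algorithms. SODA 2018.
- **[BBMRY]** P. Berman, A. Bhattacharyya, K. Makarychev, S. Raskhodnikova, G. Yaroslavtsev. Approximation algorithms for spanner problems and Directed Steiner Forest. *Inf. Comput.*, 2013.
- **[BL]** G. Bodwin, T. Le. Improved online reachability preservers. arXiv:2410.20471.
- **[BMS]** J. Balogh, R. Morris, W. Samotij. Independent sets in hypergraphs. *J. Amer. Math. Soc.*, 2015.
- **[BN]** N. Buchbinder, J. Naor. Online primal-dual algorithms for covering and packing. *Math. Oper. Res.*, 2009.
- **[CDKL]** E. Chlamtáč, M. Dinitz, G. Kortsarz, B. Laekhanukit. Approximating spanners and Directed Steiner Forest: upper and lower bounds. *ACM Trans. Algorithms*, 2020.
- **[CEGS]** C. Chekuri, G. Even, A. Gupta, D. Segev. Set connectivity problems in undirected graphs and the directed Steiner network problem. *ACM Trans. Algorithms*, 2011.
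- **[CEKP]** D. Chakrabarty, A. Ene, R. Krishnaswamy, D. Panigrahi. Online buy-at-bulk network design. *SIAM J. Comput.*, 2018.
- **[CFLP]** R. Carr, L. Fleischer, V. Leung, C. Phillips. Strengthening integrality gaps for capacitated network design and covering problems. SODA 2000.
- **[CMV]** E. Chlamtáč, Y. Makarychev, A. Vakilian. Approximating Red-Blue Set Cover and Minimum Monotone Satisfying Assignment. arXiv:2302.00213.
- **[DK]** Y. Dodis, S. Khanna. Designing networks with bounded pairwise distance. STOC 1999.
- **[FKN]** M. Feldman, G. Kortsarz, Z. Nutov. Improved approximation algorithms for Directed Steiner Forest. *J. Comput. Syst. Sci.*, 2012.
- **[GKL]** E. Grigorescu, N. Kumar, Y.-S. Lin. Approximation algorithms for directed weighted spanners. APPROX 2023; arXiv:2307.02774.
- **[GLQ]** E. Grigorescu, Y.-S. Lin, K. Quanrud. Online directed spanners and Steiner forests. APPROX 2021.
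- **[HLMT]** G. Hoppenworth, Y. Long, S. Mahabadi, J. Tarnawski. Hardness of online Directed Steiner Network. arXiv:2609.22605.
- **[HRZ]** C. Helvig, G. Robins, A. Zelikovsky. An improved approximation scheme for the Group Steiner problem. *Networks*, 2001.
- **[LMT]** Y. Long, S. Mahabadi, J. Tarnawski. Online vertex connectivity augmentation. arXiv:2611.15669.
- **[ST]** D. Saxton, A. Thomason. Hypergraph containers. *Invent. Math.*, 2015.
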